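\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Coexistence of infinitely many types in Richardson type growth models in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\zd}{{\mathbb Z}^d}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\0}{{\bf 0}}
\newcommand{\uv}{{\bf e}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\ttau}{\tilde\tau}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\coex}{\operatorname{Coex}}
\newcommand{\olle}{H\"{a}ggstr\"{o}m}

\begin{document}
\maketitle

\begin{abstract}
We consider competing infections on $\zd$, $d\ge2$, driven by independent edge weights with an arbitrary continuous distribution. No moments are assumed. We show that infinitely many infections can be placed so that, with probability as close to one as desired, each of them reaches infinitely many vertices. For exponential weights, and whenever the support contains a half line, finitely many infections coexist with positive probability if and only if their starting points have disjoint routes to infinity. We also show that the tree of infection almost surely has continuum many ends, which proves a conjecture of Newman in every dimension. The main step is to show that the limit shape has no vertices.
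\end{abstract}

\section{First Passage Percolation}

The question behind this paper is how many competing infections on $\zd$ can all grow forever. The infections spread through a random metric, the first passage percolation of Hammersley and Welsh \cite{HW}. We therefore begin with that metric and with two new results about it. General references are \cite{K,ADH}.

Throughout, $d\ge2$ and the edges of $\zd$ carry independent weights $\omega(e)\in(0,\infty)$ with a common {\bf continuous} distribution function $F$. Nothing more is assumed unless we say so. The weight $\omega(\gamma)$ of a path is the sum of the weights of its edges. The {\bf passage time} $\tau(x,y)$ is the infimum of $\omega(\gamma)$ over paths from $x$ to $y$. We write $|x|$ for the Euclidean norm, $[x]$ for a lattice point nearest to $x\in\R^d$, and $\uv_1,\dots,\uv_d$ for the coordinate vectors.

\begin{thm}[\cite{CD,K,CT}]\label{shape}
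There is a norm $\mu$ on $\R^d$ such that $\tau(\0,[nx])/n\to\mu(x)$ in probability for every $x\in\R^d$.
\end{thm}

The {\bf limit shape} is $S=\{\mu\le1\}$. Its dual $S^*$ is the set of linear functionals $\rho$ with $\rho\le\mu$. For $u\in\partial S$ let
$$N(u)=\{\rho\in S^*:\ \rho(u)=1\}.$$
We call $u$ a {\bf vertex} of $S$ if $N(u)$ has the largest possible dimension, $d-1$. Every polytope has vertices, and in the plane a vertex is a corner.

It has been a long standing problem to show that $S$ is not a polytope. In the plane this was proved for specially constructed distributions by Damron and Hochman \cite{DHo}, and for distributions with a large atom at a positive minimum by Auffinger and Damron \cite{AD}. A recent manuscript of OpenAI \cite{O} shows that the planar shape has no corners for Gamma weights and is strictly convex for exponential weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the first of these arguments to planar last passage percolation under moment conditions. They note that a similar extension should hold in first passage percolation. We know of no continuous $F$ for which the problem had been solved when $d\ge3$.

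\begin{thm}\label{vertex}
The limit shape $S$ has no vertex. In particular it is not a polytope, and if $d=2$ its boundary is $C^1$.
\end{thm}

For $d\ge3$ this is weaker than differentiability of $\mu$. We do not exclude points $u$ with $1\le\dim N(u)\le d-2$, and the results below do not require it.

Almost surely any two vertices $x,y$ are joined by a unique path of weight $\tau(x,y)$, the {\bf geodesic} $G(x,y)$. The geodesics from $x$ form a spanning tree $\Gamma(x)$, the {\bf tree of infection}. An infinite self avoiding path in $\Gamma(x)$ that starts at $x$ is an {\bf infinite geodesic}. The number of these, which is the number of ends of the tree, is denoted $K(\Gamma(x))$.

Newman \cite{N} conjectured that $K(\Gamma(\0))$ is almost surely infinite, and proved it under a curvature hypothesis on $S$ that has not been verified. For $d=2$ and under a moment condition, Hoffman \cite{H2} proved that $K(\Gamma(\0))$ is at least half the number of sides of $S$. Together with \cite{O} this settles the conjecture for planar Gamma weights. We prove it in general and determine the cardinality.

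\begin{thm}\label{ends}
Almost surely $K(\Gamma(\0))=2^{\aleph_0}$.
\end{thm}

Some hypothesis beyond ergodicity is needed here. Brito and Hoffman \cite{BH} constructed ergodic planar weights for which $S$ is a square and there are exactly four infinite geodesics from $\0$. We do not treat dependent weights.

\section{Spatial Growth Models}

Let $x_1,x_2,\dots$ be a finite or infinite list of distinct vertices, and start an infection of type $i$ at $x_i$. A vertex $z$ is infected at time $\min_j\tau(x_j,z)$. It takes type $i$, and keeps it forever, if
$$\tau(x_i,z)<\tau(x_j,z)\quad\text{for all }j\ne i.$$
Almost surely this assigns a type to every vertex. Exponential weights give the multitype Richardson model with equal rates. (For unequal rates in the plane see \cite{AEK}.) The event of {\bf coexistence}, $\coex(x_1,x_2,\dots)$, is that every type is taken by infinitely many vertices.

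\olle{} and Pemantle \cite{HP} proved that two types coexist with positive probability in the planar exponential model. Hoffman \cite{H1} and Garet and Marchand \cite{GM} extended this to all dimensions and to large classes of stationary weights. In the plane, Hoffman \cite{H2} then showed that $k$ types can coexist with probability close to one if $S$ has at least $k$ sides. This allows four types in general, and by \cite{O} any finite number for Gamma weights. Infinitely many types coexist in the planar examples of \cite{DHo,AD}. Ahlberg \cite{Ah} showed that in the plane coexistence of $k$ types is equivalent to the existence of $k$ infinite geodesics. Our main result is that for independent weights there is no limit on the number of types.

\begin{thm}\label{main}
For every $d\ge2$, every continuous $F$ and every $\epsilon>0$ there is an infinite sequence of distinct vertices $x_1,x_2,\dots$ such that
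$$\P(\coex(x_1,x_2,\dots))\ge1-\epsilon .$$
\end{thm}

Removing some types only helps the others, so the same bound holds for $x_1,\dots,x_k$. We can also say exactly which finite starting configurations allow coexistence.

\begin{thm}\label{start}
Suppose that the support of $F$ contains a half line, and let $x_1,\dots,x_k$ be distinct vertices. Then $\P(\coex(x_1,\dots,x_k))>0$ if and only if there are $k$ vertex disjoint infinite self avoiding paths starting at $x_1,\dots,x_k$.
\end{thm}

For example $\0,\uv_1,\dots,(k-1)\uv_1$ can coexist for every $k$. The case $k=2$ of this example contains the main theorem of \cite{H1} for independent weights. For two types in the Richardson model, the irrelevance of the starting configuration is due to Deijfen and \olle{} \cite{DeH}.

\section{Outline}

We first prove Theorem \ref{vertex}, by contradiction. Suppose that $u$ is a vertex. At the level of $\mu$, every sideways move from the direction $u$ then has a cost proportional to its size. Lemma \ref{shortcut} shows that a path in a cylinder of radius $R$ around $\R u$ is unlikely to avoid more than $o(R)$ of this cost. We define $w(n)$ to be the smallest $w$ for which a cylinder of length $n$ and radius $w$ is likely to be crossed with excess time at most $w$. Lemma \ref{bounds} shows that $w(n)$ tends to infinity and is $O(n^{2/3})$. Lemma \ref{growth} shows that it grows at least like $n^{3/4}$ along a geometric sequence.

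This part follows the plan of the planar argument in \cite{O}. Lemma \ref{shortcut} is a $d$ dimensional form of the estimate on fast crossings proved there by parallel trials, with one endpoint now left free. The use of a change of measure to bound a characteristic scale also comes from \cite{O}. That this step does not need Gamma weights was observed in \cite{JRS}. In place of the nested grids and the van den Berg--Kesten argument of those papers we use the comparison of two scales in Lemma \ref{growth}. Moment conditions are avoided by working in a percolation cluster, as in \cite{CT}.

Theorem \ref{vertex} implies that $S^*$ has uncountably many extreme points. In Lemma \ref{busemann} we construct a random Busemann function whose slope is any prescribed extreme point, or a random one. The use of Busemann functions and the ergodic theorem goes back to \cite{H1,H2}. The construction by averaging follows Damron and Hanson \cite{DHa}, and the conditional law given the weights is a metastate in the sense of Aizenman and Wehr \cite{AW}. Functions with different slopes lead to Theorems \ref{main} and \ref{start}.

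Theorem \ref{ends} needs a further argument, because different Busemann functions might share a geodesic. Lemma \ref{atoms} rules this out. If one geodesic carried many Busemann functions, then lowering the weight of a distant edge on it would change their law near the origin by a fixed amount. We show that no measurable function of the weights can be that sensitive.

\section{Proof}

The letter $C$ denotes positive constants that may change from line to line. Events indexed by $n$ hold {\bf with very high probability} if their complements have probability $O(n^{-r})$ for every $r$.

\subsection{Passage time estimates}

Write $\omega(e)=F^{-1}(U_e)$ with $U_e$ independent and uniform on $(0,1)$. Fix $q>0$ with $4d(2q)^{1/4}\le1/2$, and call $e$ {\bf heavy} if $U_e>2q$. As $F$ is uniformly continuous, there is $\eta>0$ such that
$$F^{-1}(s)-F^{-1}(s-q)\ge\eta\qquad\text{for all }s\in(q,1).$$
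In particular heavy edges have weight at least $\eta$. Counting paths and subsets of their edges gives
\begin{equation}\label{heavy}
\P\left(\begin{array}{c}\text{some self avoiding path of $m$ edges from $\0$}\\ \text{has fewer than $3m/4$ heavy edges}\end{array}\right)\le2^{-m}.
\end{equation}

Fix $L$ with $F(L)$ close to one, and call $e$ open if $\omega(e)\le L$. Let $\I$ be the vertex set of the infinite open cluster. We use two standard estimates:
\begin{align}
&\P(\0\text{ is in a component of }\zd\setminus\I\text{ of diameter}\ge r)\le Ce^{-r/C},\label{holes}\\
&\P(\0,x\in\I\text{ and }\tau(\0,x)>r)\le Ce^{-r/C}\qquad\text{for }r\ge C|x|.\label{chemical}
\end{align}
For (\ref{holes}), a component of $\zd\setminus\I$ has connected complement, so the edges leaving it form a minimal cutset. These edges are closed. They form a connected set when edges on a common unit square are declared adjacent \cite{Ti}, so a Peierls count applies. The bound (\ref{chemical}) for $r=C|x|$ follows from the theorem of Antal and Pisztora \cite{AP} on the graph distance in $\I$. For larger $r$, pass through a vertex of $\I$ at distance of order $r$.

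Let $\tilde x$ be the vertex of $\I$ nearest to $x$, with ties broken in a translation invariant way. Put
$$\ttau(x,y)=\tau(\tilde x,\tilde y),\qquad g(x)=\E\,\ttau(\0,x).$$
Then $\ttau$ satisfies the triangle inequality. By (\ref{holes}) and (\ref{chemical}) we have $\E\,\ttau(\0,x)^2\le C|x|^2$. Thus $g$ is subadditive and Lipschitz.

\begin{lemma}\label{conc}
With very high probability, all $x,y\in\zd$ with $|x|,|y|\le n$ satisfy:
\begin{enumerate}
\item[(a)] $|\tilde x-x|\le\log^2n$, and $G(\tilde x,\tilde y)$ has at most $Cn$ edges;
\item[(b)] $\ttau(x,y)\le\tau(x,y)+C\log^2n$;
\item[(c)] $|\ttau(x,y)-g(y-x)|\le n^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\log^2n$. By (\ref{heavy})--(\ref{chemical}), with very high probability three things hold in the ball of radius $n^2$. Every path that starts there and avoids $\I$ has diameter less than $\lambda-1$. Any $a,b\in\I$ there satisfy $\tau(a,b)\le C_1(|a-b|+\lambda)$. Every self avoiding path that starts there and has $m\ge n$ edges has weight at least $3\eta m/4$.

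These give (a). They also give (b), since the first and last vertices of $\I$ on $G(x,y)$ are within $\lambda$ of $x$ and $y$. If there are no such vertices then $|x-y|\le\lambda$.

For (c) put $h=3C_1\lambda$ and $m=C_2n$, with $C_2$ a large constant. Let $f$ be the least value of $\sum_{e\in\gamma}\min(\omega(e),h)$ over self avoiding paths $\gamma$ from $x$ to $y$ with at most $m$ edges. By (a) we have $f\le\ttau(x,y)+C\lambda h$. Conversely, cut an optimal $\gamma$ at its visits to $\I$. Consecutive visits $a,b$ have $|a-b|\le2\lambda$, so $\tau(a,b)\le h$. Hence $\tau(a,b)$ is at most the truncated weight of the piece from $a$ to $b$, whether or not an edge of that piece was truncated. As in (b) we get $\ttau(x,y)\le f+C\lambda$.

Now $f$ is a concave function of finitely many independent $[0,h]$ valued variables, with Euclidean Lipschitz constant at most $\sqrt m$. For such a function Talagrand's inequality \cite{Ta} states that
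$$\P(|f-\operatorname{Med}f|\ge s)\le4\exp(-s^2/(4mh^2)).$$
So $|\ttau(x,y)-\operatorname{Med}f|\le2n^{3/5}$ with very high probability. The second moment bound then gives $|g(y-x)-\operatorname{Med}f|\le3n^{3/5}$ for large $n$. A union bound over $x,y$ proves (c).
\end{proof}

The law of $\tau(x,\tilde x)$ does not depend on $x$. So (c) and Theorem \ref{shape} show that $g(nx)/n\to\mu(x)$. As $g$ is subadditive and Lipschitz,
\begin{equation}\label{gmu}
\mu(x)\le g(x)\le\mu(x)+o(|x|)\qquad(x\in\zd,\ |x|\to\infty).
\end{equation}

\subsection{The shape has no vertex}

In this subsection we assume that $u$ is a vertex, and constants may depend on $u$. Let
$$\phi(x)=\lim_{\theta\downarrow0}\frac{\mu(u+\theta x)-1}{\theta}=\max_{\rho\in N(u)}\rho(x).$$
The limit is uniform on bounded sets. The convex function $\phi$ is differentiable almost everywhere, and the closed convex hull of its gradients is $N(u)$. So we can choose points $v_1,\dots,v_d$ at which $\phi$ has affinely independent gradients $\rho_1,\dots,\rho_d\in N(u)$. Put
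$$\ell=\frac{\rho_1+\dots+\rho_d}{d},\qquad x^\perp=x-\ell(x)u.$$
Since $\phi$ is positively homogeneous and $\phi(x+su)=\phi(x)+s$, we may take $\ell(v_i)=0$ and $|v_i|=1$. The functionals $\rho_i-\ell$ vanish at $u$, sum to zero, and span the dual of $\ker\ell$. Hence there is $\sigma\in(0,1)$ such that
\begin{equation}\label{cone}
\mu(x)\ge\max_i\rho_i(x)\ge\ell(x)+\sigma|x^\perp|\qquad\text{for all }x.
\end{equation}
The {\bf excess} of a path $\gamma$ from $x$ to $y$ is
$$\ex(\gamma)=\omega(\gamma)-\ell(y-x).$$
It is additive under concatenation. We use the cylinders
$$Q(a,b,w)=\{x:\ a\le\ell(x)\le b,\ |x^\perp|\le w\},$$
and write $Q(w)=Q(-w,w,w)$ and $V_R=Q(-R^{d+4},R^{d+4},R)$.

\begin{lemma}\label{shortcut}
Let $\epsilon>0$. With probability tending to one as the integer $R\to\infty$, every path $\gamma$ in $V_R$ that has at least one of its endpoints $x,y$ in $Q(R)$ satisfies
$$\ex(\gamma)\ge\sigma|(y-x)^\perp|-\epsilon R.$$
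\end{lemma}

\begin{proof}
Reflecting a path through $\0$ and reversing it preserves its displacement. So it is enough to treat paths that start in $Q(R)$. Fix $i$ and write $\rho=\rho_i$ and $v=v_i$. A {\bf shortcut} is a path in $V_R$, from some $x\in Q(R)$ to some $y$, with weight less than $\rho(y-x)-\epsilon R$. Let $p=p(R)$ be the probability that one exists. By (\ref{cone}) it suffices to show that $p\to0$.

Let $\delta>0$. As $\phi$ is homogeneous and has gradient $\rho$ at $v$, there is $D\ge5$ such that $\phi(Dv+\xi)\le\rho(Dv+\xi)+\delta$ for all $\xi\in Q(2)$. For $\theta$ small enough the vector $\zeta=u/\theta+Dv$ then satisfies
\begin{equation}\label{move}
\mu(\zeta+\xi)\le\rho(\zeta+\xi)+2\delta\qquad\text{for all }\xi\in Q(2).
\end{equation}

We now search for shortcuts in a sequence of cylinders. Let $z_0=\0$. Trial $k$ succeeds if $z_k+V_R$ contains a shortcut for the weights translated by $z_k$. In that case choose one by a fixed rule that looks only at $z_k+V_R$, and let it run from $x_k$ to $y_k$. Otherwise put $x_k=y_k=z_k$. In both cases put $z_{k+1}=y_k+[R\zeta]$.

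On $z_k+V_R$ the linear function $\langle x^\perp,v\rangle$ is within $R$ of its value at $z_k$. From $z_k$ to $z_{k+1}$ it increases by at least $(D-1)R-C>2R$. So each cylinder is disjoint from the earlier ones, and its position is determined by the weights in them. The trials are therefore independent, each with success probability $p$.

Let $J=R^{3(d+4)}$, and let $\Sigma$ be the number of successes among trials $0,\dots,J-1$. The points $x_0,y_0,\dots,x_J$ lie within distance $n=C_\delta R^{4(d+4)}$ of $\0$. Also $x_{k+1}-y_k\in R(\zeta+Q(2))$. Apply Lemma \ref{conc} at scale $n$ around $\0$, and at scale $C_\delta R$ around every vertex within distance $n$ of $\0$. Using (\ref{gmu}) and (\ref{move}), with very high probability we have, for all $k<J$,
\begin{align*}
\ttau(x_k,y_k)&\le\rho(y_k-x_k)-\epsilon R\,{\bf 1}\{\text{trial $k$ succeeds}\}+\delta R,\\
\ttau(y_k,x_{k+1})&\le\rho(x_{k+1}-y_k)+3\delta R,
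\end{align*}
and also
$$\ttau(x_0,x_J)\ge\mu(x_J-x_0)-n^{2/3}\ge\rho(x_J-x_0)-\delta RJ.$$
The triangle inequality gives $\epsilon\Sigma\le5\delta J$. Since $\Sigma/J-p\to0$ in probability, $\limsup p\le5\delta/\epsilon$. As $\delta$ was arbitrary, $p\to0$.
\end{proof}

Let $A(n,w)$ be the event that some path in $Q(-n/3,4n/3,w)$ from $Q(w)$ to $nu+Q(w)$ has excess at most $w$. This event increases with $w$. Let $w(n)$ be the least positive integer $w$ with $\P(A(n,w))\ge1/2$. The next lemma bounds it from both sides. The doubling argument for the upper bound is in the spirit of Alexander \cite{Al}.

\begin{lemma}\label{bounds}
For all large $n$ we have $n^{1/(d+3)}<w(n)\le Cn^{2/3}$.
\end{lemma}

\begin{proof}
We start with the upper bound. Suppose that $|z|\le Cn$. Lemma \ref{conc}, at a scale of order $n$, shows that with very high probability every vertex $y$ of $G(\tilde\0,\tilde z)$ satisfies
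\begin{equation}\label{split}
g(y)+g(z-y)\le\tau(\tilde\0,y)+\tau(y,\tilde z)+Cn^{2/3}\le g(z)+Cn^{2/3}.
\end{equation}
Let $\Delta(n)=\inf\{g([y])-n:\ y\in\R^d,\ \ell(y)=n\}$. By (\ref{gmu}) we have $-C\le\Delta(n)\le o(n)$. Choose $z\in\zd$ with $|\ell(z)-2n|\le C$ and $g(z)\le2n+\Delta(2n)+1$. Then $|z|\le Cn$, and $G(\tilde\0,\tilde z)$ contains a vertex $y$ with $|\ell(y)-n|\le C$. Since $g$ is Lipschitz, both $g(y)$ and $g(z-y)$ are at least $n+\Delta(n)-C$. So (\ref{split}) gives
$$\frac{\Delta(n)}{n}\le\frac{\Delta(2n)}{2n}+Cn^{-1/3}.$$
Iterating this and using $\Delta(n)=o(n)$, we get $\Delta(n)\le Cn^{2/3}$.

Now choose $z\in\zd$ with $|\ell(z)-n|\le C$ and $g(z)\le n+Cn^{2/3}$. By (\ref{split}), with very high probability every vertex $y$ of $G(\tilde\0,\tilde z)$ has $\mu(y)+\mu(z-y)\le n+Cn^{2/3}$. By (\ref{cone}) and the inequality $\mu\ge|\ell|$, this forces
$$|y^\perp|\le Cn^{2/3},\qquad -Cn^{2/3}\le\ell(y)\le n+Cn^{2/3}.$$
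By Lemma \ref{conc} the excess of this geodesic is at most $Cn^{2/3}$. So it witnesses $A(n,Cn^{2/3})$.

For the lower bound let $w=\lfloor n^{1/(d+3)}\rfloor$, and suppose that $\P(A(n,w))\ge1/2$ for arbitrarily large $n$. Put $\theta=(nw^d)^{-1/2}$. For each of the at most $Cnw^{d-1}$ edges of the cylinder, independently with probability $\theta$, replace $U_e$ by its minimum with a fresh uniform variable. The new variable has density $1+\theta(1-2s)$ on $(0,1)$. The density of the new configuration with respect to the old one thus has second moment at most $(1+\theta^2)^{Cnw^{d-1}}\le e^{C/w}$. So the total variation distance between the two laws tends to zero.

On $A(n,w)$ choose a self avoiding witness for the old weights. It has at least $n/C$ edges, so by (\ref{heavy}) it has at least $n/C$ heavy edges, outside an event of vanishing probability. Each heavy edge independently loses at least $\eta$ of its weight with probability at least $\theta q$, and no edge gains weight. Moreover $\theta n\ge w^{3/2}$. Hence with probability at least $1/2-o(1)$ the witness has excess less than $-w$ for the new weights. This contradicts Lemma \ref{shortcut} with $R=w$ and $\epsilon=1$.
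\end{proof}

We now show that $w(n)$ grows too fast. A long path with small excess must contain many consecutive pieces that have small excess and lie in one thin cylinder, and this is unlikely.

\begin{lemma}\label{growth}
There is an integer $m\ge2$ such that $w(m^8n)>m^6w(n)$ for all large $n$.
\end{lemma}

\begin{proof}
Fix a large $m$, to be specified below. Put $M=m^8$, $w=w(n)$ and $W=m^6w$. We must show that $\P(A(Mn,W))<1/2$ for large $n$. By Lemma \ref{bounds} we have $W=o(n)$ and $n<w^{d+3}$. So with $R=2W$, the cylinder in the definition of $A(Mn,W)$ lies in $[jnu]+V_R$ for each $1\le j<M$. Apply Lemma \ref{shortcut} to these $M-1$ translates, with $\epsilon R=w/m^2$. All of its conclusions hold with probability $1-o(1)$, and we work on that event.

Let $\gamma$ witness $A(Mn,W)$. Let $x_0$ and $x_M$ be its ends, and for $1\le j<M$ let $x_j$ be its first vertex with $\ell(x_j)\ge jn$. Then $x_j\in[jnu]+Q(R)$ for these $j$. Let $\gamma_j$ be the piece from $x_j$ to $x_{j+1}$, and put $a_j=\ex(\gamma_j)+2w/m^2$. Lemma \ref{shortcut} gives $a_j\ge0$ for all $j$, and
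$$\sum_{j=0}^{M-1}a_j\le W+2Mw/m^2=3m^6w.$$
Let $1\le j\le M-2$, and split $\gamma_j$ at any vertex $y$. Lemma \ref{shortcut} applies to both parts. The first part also has excess at least $\ell(x_j)-\ell(y)$, because weights are positive. Therefore
\begin{equation}\label{piece}
\sigma|(y-x_j)^\perp|\le a_j,\qquad jn-a_j\le\ell(y)\le(j+1)n+C.
\end{equation}

Divide $\{0,\dots,M-1\}$ into $m^7$ blocks of $m$ consecutive indices. Some block $I$, other than the first and the last, has $\sum_{j\in I}a_j\le6w/m$. Take $m\ge24/\sigma$. Then by (\ref{piece}) the projections $y^\perp$ of all vertices of the pieces $\gamma_j$, $j\in I$, are within $w/4$ of one of them.

Fix a deterministic $w/4$-net of $\{b\in\ker\ell:\ |b|\le W\}$ with at most $Cm^{6(d-1)}$ points. Some point $b$ of the net is within $w/2$ of all these projections. Also $\ex(\gamma_j)\le w/4$ for $j\in I$. So for large $n$, each $\gamma_j$ with $j\in I$ witnesses the translate of $A(n,w-1)$ by $[jnu+b]$.

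Each of these translates has probability less than $1/2$, by the definition of $w$. For fixed $b$, those with even $j$ depend on disjoint sets of edges. Summing over $I$ and $b$,
$$\P(A(Mn,W))\le o(1)+Cm^{7+6(d-1)}\,2^{-\lfloor m/2\rfloor}.$$
Choose $m$ so that the last term is less than $1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vertex}]
If there were a vertex, Lemma \ref{growth} would give $w(m^{8k}n)\ge m^{6k}$ for some $n$ and all $k$. Since $6/8>2/3$, this contradicts Lemma \ref{bounds}. When $d=2$ it follows that every $N(u)$ is a single point. So the convex function $\mu$ is differentiable, and hence $C^1$, away from $\0$.
\end{proof}

\begin{cor}\label{extreme}
The set $S^*$ has uncountably many extreme points.
\end{cor}

\begin{proof}
Each point of $\partial S^*$ lies in a face $N(u)$, which has dimension at most $d-2$. By Carath\'eodory's theorem it is a convex combination of at most $d-1$ extreme points of $S^*$. If there were only countably many extreme points, the dual of $\R^d$ would be a countable union of proper subspaces.
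\end{proof}

\subsection{Busemann functions}

For $z\in\zd$ put
$$B_z(x)=\tau(\0,z)-\tau(x,z).$$
Regard $G(\0,z)$ as an infinite sequence of vertices that stays at $z$ after reaching it. We consider triples $(\rho,B,G)$ made of a point of $S^*$, a real function on $\zd$ and a sequence of vertices, with the product topology. For fixed $\omega$ all the triples $(\rho,B_z,G(\0,z))$ lie in one compact set, because $|B_z(x)|\le\tau(\0,x)$.

\begin{lemma}\label{busemann}
Let $\pi$ be a probability measure on the extreme points of $S^*$. There are random pairs $(\rho_k,Z_k)\in S^*\times\zd$, independent of $\omega$ and with $|Z_k|\ge k$, and probability measures $\kappa_\omega$ on triples, such that for almost every $\omega$:
\begin{enumerate}
\item[(i)] the conditional law of $(\rho_k,B_{Z_k},G(\0,Z_k))$ given $\omega$ converges weakly to $\kappa_\omega$;
\item[(ii)] under $\kappa_\omega$ the functional $\rho$ has law $\pi$, and almost surely $B(\widetilde{nx})/n\to\rho(x)$ for all $x\in\zd$.
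\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat g(z)=\E[\tau(\tilde\0,z)-\tau(\tilde z,z)]$. The integrand is at most $\ttau(\0,z)$ in absolute value, and differs from $\ttau(\0,z)$ by at most $2\tau(z,\tilde z)$. So (\ref{gmu}) and the second moment bound give $\hat g(z)=\mu(z)+o(|z|)$. By translation invariance,
\begin{equation}\label{mean}
\E[B_z(\tilde x)-B_z(\tilde\0)]=\hat g(z)-\hat g(z-x).
\end{equation}

Suppose that $\mu$ is differentiable at $v$. Let $Z$ be uniform on the lattice points of the cube $n(v+[-\delta,\delta]^d)$. Telescoping along lines parallel to $\uv_i$ shows that, as $n\to\infty$, the mean of $\hat g(Z)-\hat g(Z-\uv_i)$ tends to the average of $\partial_i\mu$ over $v+[-\delta,\delta]^d$. This average tends to $\partial_i\mu(v)$ as $\delta\to0$.

The closed convex hull of the gradients of $\mu$ is $S^*$, so every extreme point is a limit of gradients. Let $\rho_k$ have law $\pi$. Given $\rho_k$, choose a nearby gradient from a finite list, and let $Z_k$ be uniform on a corresponding cube. In this way we can arrange that $|Z_k|\ge k$ and that, conditionally on $\rho_k$ and for each $i$,
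\begin{itemize}
\item the laws of $Z_k$ and $Z_k+\uv_i$ are within $1/k$ in total variation, and
\item the mean of $\hat g(Z_k)-\hat g(Z_k-\uv_i)$ is within $1/k$ of $\rho_k(\uv_i)$.
\end{itemize}
These properties persist if the law of $(\rho_k,Z_k)$ is replaced by a convex combination of such laws with indices at least $k$.

Take continuous functions $f_1,f_2,\dots$ from triples to $[0,1]$ that separate probability measures. The vectors
$$\big(2^{-j}\,\E[f_j(\rho_k,B_{Z_k},G(\0,Z_k))\mid\omega]\big)_{j\ge1}$$
are bounded in $L^2(\P;\ell^2)$. By weak compactness and Mazur's lemma, after passing to convex combinations and a subsequence they converge almost surely. Together with the compactness noted above, this proves (i). The first claim in (ii) is immediate.

Let $\hat\P(d\omega,\cdot)=\P(d\omega)\kappa_\omega(\cdot)$, and let $T^x\omega$ be the weights seen from $x$. By the first property of $Z_k$, the $\hat\P$-law of $(\rho,\omega,B)$ is invariant under the shifts
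$$(\rho,\omega,B)\mapsto(\rho,\,T^x\omega,\,B(x+\cdot)-B(x)).$$
The function $\tilde B(x)=B(\tilde x)-B(\tilde\0)$ is an additive cocycle for these shifts, and $|\tilde B(x)|\le\ttau(\0,x)$. By (\ref{mean}), the second property of $Z_k$ and dominated convergence, the conditional mean of $\tilde B(\uv_i)$ given $\rho$ is $\rho(\uv_i)$.

By the ergodic theorem $\varrho(x)=\lim\tilde B(nx)/n$ exists almost surely and in $L^1$. A shift by $y$ changes $\tilde B(nx)$ by at most $\ttau(\0,y)+\ttau(nx,nx+y)$. So $\varrho(x)$ is invariant under all shifts, and the cocycle identity gives $\varrho(x+y)=\varrho(x)+\varrho(y)$. Also $\varrho\le\mu$, by Lemma \ref{conc} and (\ref{gmu}). Thus $\varrho$ is a random point of $S^*$ whose conditional mean given $\rho$ is $\rho$. Since $\rho$ is extreme, $\varrho=\rho$.
\end{proof}

We record three consequences. First, $|B(x)-B(\tilde x)|\le\tau(x,\tilde x)$, so $B(nx)/n\to\rho(x)$ in $\hat\P$-probability. Second, $\kappa_\omega$-almost every $(B,G)$ is a limit of $(B_z,G(\0,z))$ along a sequence with $|z|\to\infty$. So $G$ is an infinite geodesic from $\0$, and
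\begin{equation}\label{lip}
|B(y)-B(x)|\le\tau(x,y)\qquad\text{for all }x,y.
\end{equation}
Third, taking a further limit of $G(x,z)$ gives an infinite geodesic from any $x$ whose vertices $y$ satisfy
\begin{equation}\label{ray}
B(y)-B(x)=\tau(x,y).
\end{equation}

\subsection{Infinite geodesics}

The extreme points of $S^*$ form a Borel set, which is uncountable by Corollary \ref{extreme}. So it carries a probability measure $\pi$ with no atoms. Apply Lemma \ref{busemann} with this $\pi$, and let $\nu_\omega$ be the law of $G$ under $\kappa_\omega$.

\begin{lemma}\label{atoms}
Almost surely $\nu_\omega$ has no atoms.
\end{lemma}

\begin{proof}
For a heavy edge $e$, let $\omega^e$ be obtained from $\omega$ by replacing $U_e$ with $U_e-q$. This lowers the weight of $e$ by at least $\eta$. For measurable $f\ge0$,
\begin{equation}\label{lower}
\E[{\bf 1}\{e\text{ heavy}\}f(\omega^e)]\le\E f(\omega).
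\end{equation}
In particular, almost surely every $\omega^e$ has unique geodesics and satisfies part (i) of Lemma \ref{busemann}.

\medskip\noindent
{\it Step 1: lowering a distant edge has little effect.}
Fix $\alpha>0$. Let ${\mathcal E}_m(\omega)$ be the set of edges of $\Gamma(\0)$ whose endpoint $b$ farther from the root has depth in $(m,2m]$ and satisfies $\nu_\omega(b\in G)\ge\alpha$. An infinite geodesic from $\0$ has one vertex at each depth, so $|{\mathcal E}_m|\le m/\alpha$. A geodesic that uses $e$ remains a geodesic when the weight of $e$ is lowered. So by (i), if $e\in{\mathcal E}_m(\omega)$ is heavy then $e\in{\mathcal E}_m(\omega^e)$.

We claim that for every measurable real function $\psi$ and every $\beta>0$,
\begin{equation}\label{stable}
\lim_{m\to\infty}\frac1m\,\E\,\#\{e\in{\mathcal E}_m(\omega):\ e\text{ heavy},\ |\psi(\omega^e)-\psi(\omega)|\ge\beta\}=0.
\end{equation}
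Given $\delta>0$, choose $\psi_0$ depending on finitely many edges such that the event $H=\{|\psi-\psi_0|\ge\beta/2\}$ has probability at most $\delta$. If $e$ is counted in (\ref{stable}) and is not one of those edges, then $\omega\in H$ or $\omega^e\in H$. The first case contributes at most $\delta/\alpha$. By (\ref{lower}) the second contributes at most
$$\frac1m\sum_e\P(e\text{ heavy},\ e\in{\mathcal E}_m(\omega^e),\ \omega^e\in H)\le\frac1m\,\E[|{\mathcal E}_m|{\bf 1}_H]\le\frac\delta\alpha .$$
This proves (\ref{stable}).

\medskip\noindent
{\it Step 2: lowering an edge of an atom has a definite effect.}
Suppose that $\nu_\omega$ has an atom $G_*=(v_0,v_1,\dots)$. For each vertex $y$ the sequence $\tau(\0,v_i)-\tau(y,v_i)$ is nondecreasing and bounded. Call its limit $B_*(y)$. By (ii), $B$ determines $\rho$, so the law of $B$ under $\kappa_\omega$ has no atoms. Hence there are a vertex $y$ and rationals $\beta>0$ and $c$ such that
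\begin{equation}\label{gap}
\int{\bf 1}\{G=G_*\}\min(|B(y)-B_*(y)|,\eta)\,d\kappa_\omega\ge5\beta,\qquad|B_*(y)-c|<\beta.
\end{equation}
It suffices to show that, for fixed $y,\beta,c$, almost surely no $G_*$ satisfies (\ref{gap}). Put
$$\alpha=5\beta/\eta,\qquad\psi(\omega)=\int|B(y)-c|\,d\kappa_\omega,\qquad c_i=\tau(\0,v_i)-\tau(y,v_i).$$
Note that (\ref{gap}) implies $\nu_\omega(\{G_*\})\ge\alpha$.

Let $e$ be a heavy edge of $G_*$, from $a=v_{i-1}$ to $b=v_i$. Put $D=\omega(e)-\omega^e(e)\ge\eta$ and $\epsilon_i=c_i-c_{i-1}\ge0$. We mark quantities computed in $\omega^e$ with a prime. For all $x$ and $z$,
$$\tau'(x,z)=\min\{\tau(x,z),\ \tau(x,a)+\omega^e(e)+\tau(b,z),\ \tau(x,b)+\omega^e(e)+\tau(a,z)\}.$$
We also have
$$\tau(\0,a)+\omega(e)=\tau(\0,b),\qquad\tau(y,a)+\omega(e)=\tau(y,b)+\epsilon_i.$$
So the third term in the minimum is at least $\tau(\0,z)$ when $x=\0$, and at least $\tau(y,z)-\epsilon_i$ when $x=y$. Define the nonnegative numbers
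$$X=\tau(\0,b)+\tau(b,z)-\tau(\0,z),\qquad Y=\tau(y,b)+\tau(b,z)-\tau(y,z).$$
It follows that
\begin{align*}
&\tau'(\0,z)=\tau(\0,b)+\tau(b,z)-\max(X,D),\\
&\big|\tau'(y,z)-\tau(y,b)-\tau(b,z)+\max(Y,D)\big|\le\epsilon_i.
\end{align*}
Thus $B_z(y)-c_i=Y-X$, while $B_z'(y)-c_i$ is within $\epsilon_i$ of $\max(Y,D)-\max(X,D)$. Since $X=0$ when $b\in G(\0,z)$, we obtain
$$|B'_z(y)-c_i|\le|B_z(y)-c_i|-{\bf 1}\{b\in G(\0,z)\}\min(|B_z(y)-c_i|,\eta)+\epsilon_i.$$

Put $z=Z_k$, average, and let $k\to\infty$, using (i) for both $\omega$ and $\omega^e$. For large $i$, the numbers $|c_i-c|$, $|c_i-B_*(y)|$ and $\epsilon_i$ are all less than $\beta$. By (\ref{gap}) the subtracted term then has integral at least $4\beta$. Replacing $c_i$ by $c$ in the other two integrals costs at most $2\beta$. Hence
$$\psi(\omega^e)\le\psi(\omega)-\beta$$
for all but finitely many heavy edges $e$ of $G_*$.

By (\ref{heavy}) and the Borel--Cantelli lemma, for large $m$ at least $3m/2$ of the first $2m$ edges of $G_*$ are heavy. So at least $m/2$ heavy edges of $G_*$ lie in ${\mathcal E}_m$, and the count in (\ref{stable}) is at least $m/2$ for all large $m$. By (\ref{stable}) and Fatou's lemma this has probability zero.
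\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
The infinite geodesics from $\0$ form a compact metrizable space. By Lemma \ref{atoms} it almost surely carries a probability measure with no atoms. So it is uncountable, and therefore has cardinality $2^{\aleph_0}$.
\end{proof}

\subsection{Coexistence}

We prove coexistence with a margin, which will leave room to change finitely many weights.

\begin{lemma}\label{margin}
For every $\epsilon>0$ there are distinct vertices $y_1,y_2,\dots$ such that, with probability at least $1-\epsilon$, each $y_i$ is the start of an infinite geodesic $G_i$ with
\begin{equation}\label{win}
\tau(y_j,z)\ge\tau(y_i,z)+3\qquad\text{for all }z\in G_i\text{ and }j\ne i.
\end{equation}
\end{lemma}

\begin{proof}
We first find extreme points $\rho_1,\rho_2,\dots$ of $S^*$ and vectors $p_1,p_2,\dots\in\zd$ such that
$$\rho_j(p_j)>0,\qquad\rho_i(p_j)<0\quad\text{for }i<j.$$
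By Corollary \ref{extreme} there is $a\in\{\pm\uv_1,\dots,\pm\uv_d\}$ with $\rho(a)>0$ for infinitely many extreme points $\rho$. No two of these are proportional. So for some coordinate vector $b$ the ratio $\rho(b)/\rho(a)$ takes infinitely many values on them. Replacing $b$ by $-b$ if necessary, we can choose $\rho_j$ whose ratios $r_j$ are strictly increasing. Put $r_0=-\infty$, choose rationals $c_j\in(r_{j-1},r_j)$, and let $p_j\in\zd$ be a positive multiple of $b-c_ja$.

Given $\omega$, sample a function $B^i$ from the measure of Lemma \ref{busemann} with $\pi$ the point mass at $\rho_i$. Then $B^i(np_j)/n\to\rho_i(p_j)$ in probability. So we can choose $y_j=n_jp_j$ inductively, distinct from the earlier points, such that with probability at least $1-\epsilon2^{-j}$
$$B^j(y_j)\ge3+\sum_{i<j}\tau(\0,y_i),\qquad B^i(y_j)\le0\quad\text{for all }i<j.$$
With probability at least $1-\epsilon$ this holds for all $j$. Since $B^j(y_i)\le\tau(\0,y_i)$, we then have $B^i(y_i)\ge B^i(y_j)+3$ whenever $j\ne i$. Let $G_i$ be the geodesic from $y_i$ given by (\ref{ray}) for $B^i$. For $z\in G_i$ and $j\ne i$, (\ref{lip}) gives
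$$\tau(y_j,z)\ge B^i(z)-B^i(y_j)\ge B^i(z)-B^i(y_i)+3=\tau(y_i,z)+3.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $x_i=y_i$. By (\ref{win}) every vertex of $G_i$ has type $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{start}]
If $z$ has type $i$ then so does every vertex of $G(x_i,z)$. By K\"onig's lemma, coexistence therefore gives disjoint infinite paths from $x_1,\dots,x_k$.

Conversely, suppose that such paths exist. By Lemma \ref{margin}, with positive probability there are geodesics $G_1,\dots,G_k$ from $y_1,\dots,y_k$ that satisfy (\ref{win}). They are disjoint. Let $\Lambda_r=[-r,r]^d$ contain all the points $x_i$ and $y_i$. Let $z_i$ be the vertex of $G_i$ that follows its last visit to $\Lambda_{r+k}$.

Consider the finite graph made of $\Lambda_{r+k}$ and the initial segments of the $G_i$ up to $z_i$. A set of fewer than $k$ vertices misses one of the given paths from the $x_i$, one of the $G_i$, and one of the $k$ connected shells $\Lambda_{r+l}\setminus\Lambda_{r+l-1}$, $1\le l\le k$. So it cannot separate $\{x_1,\dots,x_k\}$ from $\{z_1,\dots,z_k\}$ in this graph. By Menger's theorem these two sets are joined by $k$ disjoint paths. The paths avoid the part of each $G_i$ after $z_i$.

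There are only countably many possibilities for these paths. After relabeling the $y_i$, we can therefore fix paths $P_i$ from $x_i$ to $z_i$ that occur in this way with positive probability. Let $\mathcal W$ be the finite set of edges with an endpoint in $\bigcup_i(P_i\setminus\{z_i\})$. By shrinking the event we can also fix numbers $s_i$ and $h$ such that on it
$$s_i\le\tau(y_i,z_i)\le s_i+1,\qquad\tau(y_i,v)\le h$$
for all $i$ and all endpoints $v$ of edges in $\mathcal W$.

Resample the weights in $\mathcal W$ independently. This gives a configuration $\omega'$ with the same law as $\omega$. The support of $F$ contains a half line. So for a large constant $c$ the following hold together with positive probability: the event above occurs for $\omega$; each $P_i$ has $\omega'(P_i)\in[s_i+c,s_i+c+1]$; and all other edges of $\mathcal W$ have $\omega'$-weight greater than $h+c+2$. Call these other edges slow.

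Let $z$ be a vertex of $G_i$ after $z_i$. Following $P_i$ and then $G_i$ shows that
$$\tau'(x_i,z)\le s_i+c+1+\tau(z_i,z)\le\tau(y_i,z)+c+1.$$
Now take $j\ne i$ and a self avoiding path from $x_j$ to $z$. Suppose first that it uses a slow edge, and let $v$ be the end of its last edge in $\mathcal W$. Then its $\omega'$-weight is at least
$$h+c+2+\tau(v,z)\ge\tau(y_i,z)+c+2.$$
If it uses no slow edge, then it follows $P_j$ to $z_j$. After that it uses no edge of $\mathcal W$, because each $P_l$ entered from $z_l$ is a dead end. By (\ref{win}) its $\omega'$-weight is then at least
$$s_j+c+\tau(z_j,z)\ge\tau(y_j,z)+c-1\ge\tau(y_i,z)+c+2.$$
So in $\omega'$ the whole tail of $G_i$ has type $i$, for every $i$. Hence $\P(\coex(x_1,\dots,x_k))>0$.
\end{proof}

\end{document}
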